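\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\Sample}{\mathsf{Sample}}
\newcommand{\Coin}{\mathsf{Coin}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bU}{\mathbf{U}}
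\newcommand{\bW}{\mathbf{W}}

\title{Marton's conjecture in polynomial time\\ for all groups of bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arunachalam, Dutt, Grewal and Gupte recently made the polynomial Freiman--Ruzsa theorem in $\F_2^n$ algorithmic, with running time $\poly(n,K)$. We extend their theorem to every abelian group $G$ of torsion $m$. From samples of and membership queries to a set $A\subseteq G$ with $|A+A|\le K|A|$, we find a subgroup of size at most $|A|$ such that $(2K)^{O(\log^2 m)}$ of its cosets cover $A$. The running time is $(2K)^{\operatorname{polylog} m}\poly(\log|G|)$.

The covering bound is new even as an existence statement: the exponent of Gowers, Green, Manners and Tao is $O(m^3)$, and $\Omega(\log m)$ is necessary for prime $m$. The algorithm also gives more in $\F_2^n$. Its output is competitive with the best subspace for the given set, its covering exponent is at most $15+\eps$, and a local version uses a number of queries independent of $n$.
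\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Marton's conjecture, also called the polynomial Freiman--Ruzsa (PFR) conjecture, is now a theorem of Gowers, Green, Manners and Tao~\cite{GGMT25,GGMT26}. A finite abelian group $G$ has \emph{torsion} $m\ge2$ if $mG=\{0\}$. The \emph{doubling constant} of a nonempty set $A\subseteq G$ is $|A+A|/|A|$. It equals $1$ exactly when $A$ is a coset of a subgroup, and the theorem says that sets of small doubling stay close to this example. Write $\cov(V)$ for the number of cosets of a subgroup $V$ that meet $A$.

\begin{theorem}[PFR theorem~\cite{GGMT26}]\label{thm:ggmt}
If $G$ has torsion $m$ and $A\subseteq G$ is nonempty with $|A+A|\le K|A|$, then some subgroup $V$ has $|V|\le|A|$ and $\cov(V)\le(2K)^{O(m^3)}$.
\end{theorem}

For $G=\F_2^n$ the best known bound is $2K^9$, due to Liao~\cite{Liao24}.

In algorithmic applications $A$ is too large to list. One can only draw uniform samples from it and ask whether a given point belongs to it. In this model Arunachalam, Dutt, Grewal and Gupte~\cite{ADGG26} showed that, for $G=\F_2^n$, a subspace with $|V|\le|A|$ and $\cov(V)\le K^{O(1)}$ can be found in time $\poly(n,K)$. Their algorithm follows the characteristic-two proof step by step, and its covering exponent is an unspecified constant. Two questions remain.
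\begin{center}
\emph{Can such a subgroup be found in polynomial time in every group of bounded torsion?\\ How close to the best subgroup can an efficient algorithm get?}
\end{center}

\subsection{Main result}

We answer the first question and give a bound for the second. Let $\cov^*$ be the minimum of $\cov(H)$ over subgroups $H$ with $|H|\le|A|$. All implied constants in this paper are absolute.

\begin{theorem}[Algorithmic PFR in bounded torsion]\label{thm:main}
Let $G=\Z_{m_1}\times\dots\times\Z_{m_n}$ have torsion $m$, let $0<\eps\le\frac12$ and $0<\delta<1$, and let $A\subseteq G$ be nonempty with $|A+A|\le K|A|$. There is a randomized algorithm that takes $K$, uniform samples from $A$ and a membership oracle for $A$, and outputs generators of a subgroup $V$. With probability at least $1-\delta$ we have $|V|\le|A|$ and
\begin{enumerate}
\item[(i)] $\cov(V)\le(2K)^{O(\log^2m)}$;
\item[(ii)] $\cov(V)=O\bigl(m\,K^{1+\eps}(\cov^*)^{3+\eps}\bigr)$;
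\item[(iii)] if $m=2$, then $\cov(V)=O(K^{15+\eps})$.
\end{enumerate}
The time and the number of oracle calls are at most $(2K)^{(\eps^{-1}\log m)^{O(1)}}\poly(n,\log(1/\delta))$.
\end{theorem}

For each fixed $m$ and $\eps$ the running time is $\poly(n,K,\log(1/\delta))$, so part (i) with $m=2$ is the main theorem of~\cite{ADGG26}. By part (ii), any future improvement of the existential exponent carries over to the same algorithm.

Part (i) also improves Theorem~\ref{thm:ggmt}. It rests on the following statement, in which $\dd$ is the entropic Ruzsa distance and $X'$ is an independent copy of $X$.

\begin{theorem}[Entropic PFR with a polylogarithmic constant]\label{thm:entropic}
For every random variable $X$ in a finite abelian group of torsion $m$, there is a subgroup $H$ with
\[
\dd[X;U_H]\le O(\log^2m)\cdot\bigl(\ent[X+X']-\ent[X]\bigr).
\]
\end{theorem}

The exponent in (i) is within a factor $O(\log m)$ of optimal for prime $m$, by a standard example. Let $\ell=\lfloor\sqrt m\rfloor$ and $A=\{0,\dots,\ell-1\}^n\subseteq\F_m^n$, and take $K=2^n$. A subspace with $|V|\le|A|$ has dimension $k\le n/2$. A point in a given coset of $V$ is determined by $k$ of its coordinates, so each coset contains at most $\ell^k$ points of $A$. Hence $\cov(V)\ge\ell^{n/2}=K^{(\log\ell)/2}$.

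The factor $\poly(n)$ in the number of oracle calls is needed only to write down generators.

\begin{theorem}[Local version]\label{thm:local}
In the setting of Theorem~\ref{thm:main}, there is an algorithm that makes $(2K)^{\log^{O(1)}(2m)}$ oracle calls and group operations, independently of $n$, and outputs two randomized procedures. With probability at least $2/3$ there is a subgroup $V$ with $\cov(V)$ and $|V|/|A|$ both at most $(2K)^{O(\log^2m)}$, such that the following hold.
\begin{itemize}
\item The first procedure decides whether any given $y\in G$ lies in $V$, with error probability at most $0.1$.
\item The second samples from a law within total variation distance $0.01$ of uniform on $V$.
\item Each call makes $(2K)^{\log^{O(1)}(2m)}$ oracle calls and group operations in expectation.
\end{itemize}
\end{theorem}

We do not match Liao's existential exponent $9$ algorithmically, and we have not optimized the exponent in the running time.

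\paragraph{Prior work.}
The first PFR algorithms~\cite{ACDG26,CBADG26} work in $\F_2^n$ and have running time exponential in $K$. This was made polynomial in~\cite{ADGG26}, whose extraction step makes order $n\log n$ calls to its samplers. We know of no earlier polynomial-time PFR algorithm for $m>2$, and of no improvement on the exponent $O(m^3)$. In the spirit of Theorem~\ref{thm:local}, Castro-Silva, Golovnev, Gur and Wolf~\cite{CGGW26} give a quantum quadratic Goldreich--Levin algorithm with implicit output and few queries. Raghavan~\cite{Rag25} proves a Freiman--Ruzsa theorem in all abelian groups with the superpolynomial loss $\exp(O_\eps(\log^{1+\eps}2K))$.

\paragraph{Our approach.}
We separate the algorithm from the existence proof. The algorithm repeatedly tosses a fair coin and replaces the current random variable by a sum or by a fiber. We show that this walk converges quickly in any group where the entropic PFR theorem holds, using that theorem as a black box. We then prove Theorem~\ref{thm:entropic} by a short argument that does not need to be efficient.

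Several ingredients come from earlier work.
\begin{itemize}
\item Sums, fibers and the fibering inequality~\eqref{eq:fibering} are from~\cite{GGMT25,GGMT26}.
\item The sampler-and-coin model, its implementation of sums and fibers, bucketing, and the final test by two densities are from~\cite{ADGG26}. We modify bucketing so that it loses arbitrarily little information.
\item The walk is a variant of Ar{\i}kan's polarization process~\cite{Ari09}. Supermartingales attached to quotients appear in~\cite{AT12}, and square-root potentials in~\cite{BGNRS22}. PFR was applied to a related process for Reed--Muller codes in~\cite{ASSV24}.
\item Lemma~\ref{lem:torsion} is a Shannon-entropy counterpart of an inequality of Polcyn, Reiher and Schoen~\cite[Proposition~4.1]{PRS26}, who use it for Bogolyubov's lemma. The idea of telescoping second differences of entropy is also theirs.
\item The plan of first passing to a variable whose iterated sums grow slowly is used in~\cite{Rag25}.
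\end{itemize}

\subsection{Applications}

A standard equivalent form of Marton's conjecture concerns approximate homomorphisms. We obtain an efficient version over every prime field.

\begin{corollary}\label{cor:hom}
Let $p$ be prime and let $f:\F_p^n\to\F_p^{n'}$ be such that $f(x+y)-f(x)-f(y)$ takes at most $K$ values. Given $K$ and query access to $f$, one can find, with probability $1-\delta$, a linear map $g$ such that $f-g$ takes at most $(2K)^{O(\log^2p)}$ values. The running time is $(2K)^{\log^{O(1)}(2p)}\poly(n,n',\log(1/\delta))$.
\end{corollary}

\section{Technical overview}

\subsection{The existential argument}

Let $g(k)$ be the entropy of a sum of $k$ independent copies of $X$, minus the entropy of $X$. Small doubling bounds $g(2)$, but $g(k)$ may still grow linearly.

\paragraph{From slow growth to a subgroup.}
Suppose that we control $g(a^5)$, where $a$ is a large multiple of $m$. Reveal $m+1$ noisy copies $X+N_0,\dots,X+N_m$, where each $N_i$ is a sum of $a$ copies of $X$. The noise is heavy, so little is learned about $X$. Because $(m+1)x=x$ in $G$, the posterior law of $X$ nevertheless grows more slowly than $X$ did: its growth up to scale $(2a)^5$ is barely more than $g(a^5)$. We repeat this with $a$ doubled each time. The losses are summable, and the limiting posterior has bounded growth at all scales. It therefore lies in a coset of a small subgroup.

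\paragraph{From small doubling to slow growth.}
Replace $X$ at random by the sum $X+X'$ or by the fiber $(X\mid X+X')$. Each $g(2^j)$ is a supermartingale for this process, and it fluctuates when the doubling at scale $2^j$ differs from the doubling at scale $1$. A logarithmic potential shows that within $O(J^2)$ steps we reach a variable whose $g(2^J)$ is at most $O(J)$ times the original doubling. Taking $J=O(\log m)$ proves Theorem~\ref{thm:entropic}.

\subsection{Our algorithmic approach}

\paragraph{Why a blind walk converges.}
For any subgroup $H$, twice the distance from $X$ to $U_H$ is the sum of two nonnegative terms. One is the entropy of $X$ modulo $H$. The other is the entropy that $X$ lacks inside the cosets of $H$. Neither increases on average under a random sum or fiber. Their difference is $\ent[X]-\log|H|$, which moves up or down by the doubling of $X$, so at least one of them fluctuates. By PFR, for the best $H$ this fluctuation is comparable to the terms themselves, and so the sum of their square roots decays geometrically. The walk also does not drift away from any fixed subgroup, which gives parts (ii) and (iii) of Theorem~\ref{thm:main}.

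\paragraph{Running the walk to the end.}
A step at doubling $\sigma$ multiplies the cost of sampling by about $2^{O(\sigma)}$, so geometric decay gives polynomial total cost. As in~\cite{ADGG26}, we keep rejection sampling efficient by bucketing. Our buckets are wide and randomly shifted. They disturb the walk so little that it ends close in total variation to a uniform law on a coset, from which the subgroup can be read off.

\section{Preliminaries}

Groups are finite and abelian, and $\log$ has base $2$. We write $U_A$ for a uniform element of $A$, $p_X$ for the law of $X$, $\ent$ for entropy and $\MI$ for mutual information. We use standard facts about entropy, including the inequalities of Han and Pinsker~\cite{CT06}.

\subsection{Entropic Ruzsa distance}

For independent $X,Y,Z$ we have (see~\cite[Appendix~A]{GGMT25})
\begin{equation}\label{eq:kv}
\ent[X]\le\ent[X+Y],\qquad \ent[X+Y+Z]-\ent[X+Y]\le\ent[X+Z]-\ent[X].
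\end{equation}
The entropic Ruzsa distance $\dd[X;Y]=\ent[X-Y]-\frac12\ent[X]-\frac12\ent[Y]$, computed on independent copies, is nonnegative and satisfies the triangle inequality. The \emph{doubling} of $X$ is
\[
\sigma[X]=\ent[X+X']-\ent[X]=\dd[X;-X].
\]
Thus $\dd[X;X]\le2\sigma[X]$, and $\sigma[U_A]\le\log K$ when $|A+A|\le K|A|$.

For a subgroup $H$, define
\[
q_H[X]=\ent[X+U_H]-\log|H|,\qquad u_H[X]=\ent[X+U_H]-\ent[X].
\]
Here $q_H[X]$ is the entropy of $X$ modulo $H$, and $u_H[X]$ is the Kullback--Leibler divergence of $X$ from $X+U_H$. Both are nonnegative, and
\begin{equation}\label{eq:qu}
q_H[X]+u_H[X]=2\dd[X;U_H],\qquad q_H[X]-u_H[X]=\ent[X]-\log|H|.
\end{equation}
For a subgroup $V$ we have $q_H[U_V]=\log[V:V\cap H]$ and $u_H[U_V]=\log[H:V\cap H]$. Our potential is
\[
\Psi[X]=\min_H\Bigl(\sqrt{q_H[X]}+\sqrt{u_H[X]}\Bigr).
\]

\begin{lemma}\label{lem:basic}
Let $V$ attain the minimum in $\Psi[X]$.
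\begin{enumerate}
\item[(a)] $\sigma[X]\le q_V[X]+u_V[X]\le\Psi[X]^2$.
\item[(b)] For every subgroup $H$, $q_H[U_V]\le q_H[X]+\Psi[X]^2$ and $u_H[U_V]\le u_H[X]+\Psi[X]^2$.
\item[(c)] $X$ is within total variation distance $\Psi[X]$ of the uniform law on a coset of $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:kv}, $\ent[X+X']\le\ent[U_V+X+X']\le2\ent[X+U_V]-\log|V|$, which gives (a). Similarly,
\[
\ent[U_V+U_H]\le\ent[X+U_V]+\ent[X+U_H]-\ent[X].
\]
Subtracting $\log|H|$ or $\log|V|$ gives (b). By Pinsker's inequality, $X$ is within $\sqrt{u_V[X]}$ of $X+U_V$. The heaviest coset of $V$ has mass at least $2^{-q_V[X]}\ge1-\sqrt{q_V[X]}$, which gives (c).
\end{proof}

\begin{fact}\label{fact:int}
An integer-valued $W$ with $\E|W|\le x$ has $\ent[W]\le4\sqrt x$.
\end{fact}
\begin{proof}
Geometric laws maximize entropy for a given mean, so $\ent[|W|]\le\log(1+x)+x\log(1+1/x)$. The sign adds at most $\min(1,x)$. Now use $\ln(1+t)\le\sqrt t$.
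\end{proof}

\subsection{Labelled variables}

A \emph{labelled variable} $\bX=(X\mid Z)$ is a $G$-valued variable $X$ together with a label $Z$. Its entropy is $\ent[\bX]=\ent[X\mid Z]$. A \emph{refinement} of $\bX$ is obtained by adding information to the label. To add labelled variables, we take independent copies and keep all their labels. The inequalities~\eqref{eq:kv} and the triangle inequality extend to labelled variables by conditioning on the labels and averaging.

Let $\bX^{*k}$ be the sum of $k$ independent copies of $\bX$, and put
\[
h_\bX(k)=\ent[\bX^{*k}],\qquad g_\bX(k)=h_\bX(k)-h_\bX(1).
\]
Refining $\bX$ can only decrease $h_\bX$. By~\eqref{eq:kv}, $h_\bX$ is nondecreasing and concave, and
\begin{equation}\label{eq:slope}
h_\bX(k+1)-h_\bX(k)\le\frac{g_\bX(k+1)}{k},\qquad
h_\bW(k)\le\ent[\bU]+k\bigl(\ent[\bU+\bW]-\ent[\bU]\bigr)
\end{equation}
for all labelled $\bU$ and $\bW$.

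\subsection{Additive combinatorics}

The following result is the step from which Liao deduces the exponent $9$. We use it only for Theorem~\ref{thm:main}(iii).

\begin{theorem}[\cite{Liao24}]\label{thm:liao}
If $A\subseteq\F_2^n$ is nonempty and $|A+A|\le K|A|$, then there are a subspace $H$ and a point $t$ with $|A\cap(t+H)|\ge K^{-4}\sqrt{|A||H|}$.
\end{theorem}

\section{PFR with a polylogarithmic exponent}

Theorem~\ref{thm:entropic} follows from two propositions. Only the first uses torsion.

\begin{proposition}\label{prop:subgroup}
For every labelled variable $\bX$ in a group of torsion $m$, there is a subgroup $H$ with $\dd[\bX;U_H]\le2g_\bX\bigl((32m)^5\bigr)$.
\end{proposition}

\begin{proposition}\label{prop:growth}
For every random variable $X$ in a finite abelian group and every integer $J\ge1$, there is a labelled variable $\bY$ with $\dd[X;\bY]\le21J^2\sigma[X]$ and $g_\bY(2^J)\le110J\sigma[X]$.
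\end{proposition}

\subsection{From slow growth to a subgroup}

\begin{lemma}\label{lem:torsion}
Let $U,N_0,\dots,N_m$ be independent variables in a group of torsion $m$, and let $R=(N_i-N_0)_{i=1}^m$. Then
\[
m\,\ent[U+N_0\mid R]+\ent[U+N_0+\dots+N_m]\le\sum_{i=0}^m\ent[U+N_i].
\]
\end{lemma}
\begin{proof}
Put $S=U+\sum_jN_j$ and $S_i=\sum_{j\ne i}N_j$. Since $S_i$ has $m$ terms, $S_i=\sum_{j\neq i}(N_j-N_0)$ is a function of $R$. In particular $\ent[S\mid R]=\ent[U+N_0\mid R]$.

Draw $N'=(N'_0,\dots,N'_m)$ from the conditional law of $(N_0,\dots,N_m)$ given $R$, independently of everything else given $R$. The coordinates of $N'$ are independent, and $\MI[S:N']=\MI[S:R]$. Let $N'_{-i}$ be $N'$ with coordinate $i$ removed. Its coordinates sum to $S_i$, so
\[
\MI[S:N'_{-i}]\ge\MI[S:S_i]=\ent[S]-\ent[U+N_i].
\]
Independence gives $\sum_i\ent[N'_{-i}]=m\ent[N']$, and Han's inequality gives $\sum_i\ent[N'_{-i}\mid S]\ge m\ent[N'\mid S]$. Subtracting, $\sum_i\MI[S:N'_{-i}]\le m\,\MI[S:N']$. Therefore
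\[
(m+1)\ent[S]-\sum_i\ent[U+N_i]\le m\bigl(\ent[S]-\ent[S\mid R]\bigr),
\]
which rearranges to the claim.
\end{proof}

\begin{lemma}\label{lem:speedup}
Let $\bX$ be a labelled variable in a group of torsion $m$, let $a\ge2m$ be an integer, and put $g=g_\bX(a^5)$. Then $\bX$ has a refinement $\bY$ with
\[
\ent[\bY]\ge\ent[\bX]-\frac{(m+1)g}{a},\qquad h_\bY\bigl((2a)^5\bigr)\le h_\bX(a^5)+\frac{16g}{a}.
\]
\end{lemma}
\begin{proof}
Write $\bX=(X\mid Z)$ and $h=h_\bX$. Let $N_0,\dots,N_m$ be independent copies of $\bX^{*a}$, independent of $\bX$, and let $B$ collect their labels. Define
\[
\bY=(X\mid Z,\,B,\,X+N_0,\dots,X+N_m).
\]
Given $X$ and the labels, the observations $X+N_i$ are independent. Hence
\[
\ent[\bX]-\ent[\bY]\le\sum_{i=0}^m\MI[X:X+N_i\mid Z,B]=(m+1)\bigl(h(a+1)-h(a)\bigr)\le\frac{(m+1)g}{a}
\]
by~\eqref{eq:slope}. This is the first claim.

Let $R=(N_i-N_0)_i$ and $\bW=(N_0\mid R,B)$. The label of $\bY$ determines $R$, $B$ and $X+N_0$. So, up to a sign and a translation known from the label, $\bY$ is a refinement of $\bW$. Thus $h_\bY(k)\le h_\bW(k)$ for all $k$.

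Put $f(s)=h(as)$ and $f'(s)=f(s+1)-f(s)$. The function $f'$ is nonnegative and nonincreasing. Apply Lemma~\ref{lem:torsion} with $\bU=\bX^{*as}$, conditioned on all labels. It gives $m\ent[\bU+\bW]+f(s+m+1)\le(m+1)f(s+1)$, and so
\[
\ent[\bU+\bW]-\ent[\bU]\le\frac1m\sum_{i=1}^m\bigl(f'(s)-f'(s+i)\bigr)\le f'(s)-f'(s+m).
\]
Sum the right side over the $a^3$ values $s=ma^3,\,m(a^3+1),\dots,m(2a^3-1)$. The sum telescopes and is at most $f'(ma^3)$. By concavity and $2ma^4\le a^5$, we have $f'(ma^3)\le g/(ma^3)$. So one of these values of $s$ has $\ent[\bU+\bW]-\ent[\bU]\le g/(ma^6)$. It also has $\ent[\bU]=h(as)\le h(a^5)$. Now~\eqref{eq:slope} with $k=32a^5$ gives
\[
h_\bW\bigl((2a)^5\bigr)\le h(a^5)+\frac{32g}{ma}\le h(a^5)+\frac{16g}a.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subgroup}]
Let $a_t=2^t\cdot32m$, so that $\sum_{t\ge0}1/a_t=1/(16m)$. Start from $\bX_0=\bX$, and obtain $\bX_{t+1}=(X\mid Z_{t+1})$ from $\bX_t=(X\mid Z_t)$ by Lemma~\ref{lem:speedup} with $a=a_t$. Put $g_t=g_{\bX_t}(a_t^5)$. Then $g_{t+1}\le(1+(m+17)/a_t)g_t$. Since $(m+17)/(16m)<\ln2$, we have $g_t\le2g_0$ for all $t$. Summing the errors in the lemma gives
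\[
\ent[\bX_t]\ge\ent[\bX]-g_0,\qquad h_{\bX_t}(a_t^5)\le h_\bX(a_0^5)+g_0=\ent[\bX]+2g_0 .
\]
Let $Z_\infty=(Z_t)_{t\ge0}$ and $\bX_\infty=(X\mid Z_\infty)$. By martingale convergence, $\ent[\bX_\infty]\ge\ent[\bX]-g_0$. Since $\bX_\infty$ refines every $\bX_t$, we also have $h_{\bX_\infty}(k)\le\ent[\bX]+2g_0$ for every $k$.

The characters $\chi$ for which $\chi(X)$ is almost surely a function of $Z_\infty$ form a group. Let $H\le G$ be its annihilator. Then $Z_\infty$ determines $X$ modulo $H$, so
\[
q_H[\bX]\le\MI[X:Z_\infty\mid Z_0]\le g_0.
\]
Every other character has $\E\bigl|\E[\chi(X)\mid Z_\infty]\bigr|<1$. The corresponding conditional Fourier coefficient of $\bX_\infty^{*k}$ therefore tends to $0$ in mean. So the conditional law of $\bX_\infty^{*k}$ approaches the uniform law on a coset of $H$, and
\[
\log|H|=\lim_{k\to\infty}h_{\bX_\infty}(k)\le\ent[\bX]+2g_0.
\]
Finally, $\dd[\bX;U_H]=q_H[\bX]+\frac12(\log|H|-\ent[\bX])\le2g_0$.
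\end{proof}

\subsection{From small doubling to slow growth}

For $\bX=(X\mid Z)$ and an independent copy $(X'\mid Z')$, define
\[
\bX^+=\bX^{*2},\qquad \bX^-=(X\mid X+X',Z,Z').
\]
Let $S$ and $S'$ be two independent $k$-fold sums. Conditionally on the labels, $\ent[S]+\ent[S']=\ent[S+S']+\ent[S\mid S+S']$. Revealing each $X_i+X_i'$ separately can only lower the last term. Hence
\begin{equation}\label{eq:fibering}
h_{\bX^-}(k)\le2h_\bX(k)-h_\bX(2k),\qquad\text{with equality for }k=1.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Put $\sigma=\sigma[X]$. If $\sigma=0$, take $\bY=X$. Otherwise let $\bX_0=X$, and let $\bX_{t+1}$ be $\bX_t^+$ or $\bX_t^-$ with probability $\frac12$ each. Expectations below are over these choices.

For the current variable $\bX$, write $g_j=g_\bX(2^j)$ and $x_j=g_{j+1}-g_j-g_1$. By definition and by~\eqref{eq:fibering},
\begin{equation}\label{eq:pm}
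g_{\bX^+}(2^j)=g_j+x_j,\qquad g_{\bX^-}(2^j)\le g_j-x_j.
\end{equation}
In particular $\E\,g_{\bX_t}(2)\le\sigma$ for all $t$.

Each move increases the distance to $X$ by at most $g_1/2$. For $\bX^+$ this follows from $\ent[X-\bX^+]-\ent[\bX^+]\le\ent[X-\bX]-\ent[\bX]$, a case of~\eqref{eq:kv}. For $\bX^-$ it follows from $\ent[X-\bX^-]\le\ent[X-\bX]$ and $\ent[\bX^-]=\ent[\bX]-g_1$. Thus
\begin{equation}\label{eq:move}
\E\,\dd[X;\bX_t]\le(2+t/2)\sigma.
\end{equation}

Set $\Lambda=(J+1)\sigma$ and
\[
P=\frac1J\sum_{j=1}^J\ln\Bigl(1+\frac{g_j}\Lambda\Bigr),\qquad
\ell=\ln\Bigl(1+\frac{g_{J+1}}\Lambda\Bigr),\qquad y_j=\frac{x_j}{\Lambda+g_j}.
\]
Then $0\le P\le\ell$. By~\eqref{eq:pm} and the Cauchy--Schwarz inequality, the expected change of $P$ in one move is at most
\[
\frac1{2J}\sum_{j=1}^J\ln(1-y_j^2)\le-\frac1{2J^2}\Bigl(\sum_{j=1}^Jy_j\Bigr)^2 .
\]
Using $v\ge\ln(1+v)$, we also have
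\[
\sum_{j=1}^Jy_j\ge\sum_{j=1}^J\ln\frac{\Lambda+g_{j+1}}{\Lambda+g_j}-\frac{Jg_1}\Lambda\ge\ell-\frac{g_1}{\sigma}.
\]

Let $P_t$ and $\ell_t$ be the expectations of $P$ and $\ell$ at time $t$. Suppose that $\ell_t\ge2$ for all $t\le10J^2$. For these $t$, Jensen's inequality and $\E g_1\le\sigma$ give
\[
P_{t+1}\le P_t-\frac{(\ell_t-1)^2}{2J^2}\le P_t-\frac{\max(1,P_t^2/4)}{2J^2}.
\]
While $P_t$ is positive, $1/P_t$ grows by at least $1/(8J^2)$ per step, so $P_{8J^2}\le1$. After $2J^2+1$ further steps $P_t$ is negative, which is impossible.

Hence $\ell_t<2$ for some $t\le10J^2$. By Markov's inequality, at this time $\ell<4$ with probability more than $1/2$. By~\eqref{eq:move}, $\dd[X;\bX_t]\le21J^2\sigma$ with probability at least $2/3$. Let $\bY$ be an outcome with both properties. Then $g_\bY(2^J)\le e^4\Lambda\le110J\sigma$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:entropic}]
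Apply Proposition~\ref{prop:growth} with $J=\lceil5\log(32m)\rceil$, and then apply Proposition~\ref{prop:subgroup} to $\bY$. The triangle inequality gives $\dd[X;U_H]\le(21J^2+220J)\,\sigma[X]$.
\end{proof}

\section{Walking to a subgroup}

In this section $G$ is any finite abelian group, and $C\ge1$ is a known number such that
\begin{equation}\label{eq:C}
\min_H\dd[X;U_H]\le C\sigma[X]\qquad\text{for every $G$-valued }X.
\end{equation}
By~\eqref{eq:qu}, this implies $\Psi[X]^2\le4C\sigma[X]$. The variables in this section carry no labels. A \emph{step} of computation is an oracle call, a group operation, or a random choice.

\begin{definition}[Access, after~\cite{ADGG26}]
\emph{Access} to $X$ is a pair of procedures using fresh randomness on each call. $\Sample$ returns a copy of $X$. $\Coin(x)$ accepts with probability $r(x)=p_X(x)/M$, for some number $M$ that need not be known. The \emph{slack} is
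\[
\Delta[X]=\E\log(1/r(X))=\ent[X]+\log M.
\]
The access has \emph{cost} $c\ge1$ if $\Sample$, and $\Coin(x)$ for every $x$, take at most $c$ steps in expectation.
\end{definition}

The two oracles for $A$ give access to $U_A$ with slack $0$ and cost $1$. Put $\eta=10^{-7}$ and $D=\log(2K)$.

\begin{theorem}\label{thm:walk}
Let $|A+A|\le K|A|$ and $0<\eps\le\frac12$. There is a number $Q=2^{(C/\eps)^{O(1)}D}$ such that the output $X_T$ of Algorithm~\ref{alg:walk} below has the following properties.
\begin{enumerate}
\item[(a)] For every subgroup $H$, $\E\,q_H[X_T]\le q_H[U_A]$ and $\E\,u_H[X_T]\le u_H[U_A]+\eps D$.
\item[(b)] With probability at least $1-\eps/4$, the algorithm finishes within $Q$ steps, $\Psi[X_T]\le\eta$, and the access to $X_T$ has cost at most $Q$ and slack at most $\log Q$.
\end{enumerate}
\end{theorem}

\subsection{Sums and fibers}

A \emph{move} from $X$ produces a variable $Y$ as follows. With probability $\frac12$, $Y=X+X'$. Otherwise we draw $z$ from the law of $X+X'$ and let $Y=(X\mid X+X'=z)$.

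\begin{lemma}\label{lem:move}
Let $\gamma=1/(512C^2)$. A move has the following properties.
\begin{enumerate}
\item[(a)] For every subgroup $H$, $\E\,q_H[Y]\le q_H[X]$ and $\E\,u_H[Y]\le u_H[X]$.
\item[(b)] $\E\,\Psi[Y]\le(1-\gamma)\Psi[X]$.
\item[(c)] Access to $X$ of cost $c$ yields, after at most two calls, access to $Y$ of cost $O(c/\zeta)$. Here $\zeta\in(0,1]$ depends on the move, $\E\log(1/\zeta)\le\Delta[X]+\sigma[X]$, and $\E\Delta[Y]\le2\Delta[X]+\sigma[X]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q,u$ be the values of $q_H,u_H$ at $X$. Let $q^+,u^+$ be their values at the sum, and $q^-,u^-$ their averages over the fibers. Writing a bar for reduction modulo $H$,
\[
q^-=\ent[\bar X\mid X+X']\le\ent[\bar X\mid\bar X+\bar X']=2q-q^+.
\]
The sum has entropy $\ent[X]+\sigma[X]$, and the fibers have average entropy $\ent[X]-\sigma[X]$. By~\eqref{eq:qu} it follows that
\[
u^++u^-\le2u,\qquad(q^+-q^-)+(u^--u^+)=2\sigma[X].
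\]
This proves (a).

For (b), let $H$ attain $\Psi=\Psi[X]$. If $\Psi=0$, use (a). Otherwise, note that if $v_1,v_2\ge0$, $v_1+v_2\le2v$, $v\le\Psi^2$ and $x=|v_1-v_2|/2$, then
\[
\frac{\sqrt{v_1}+\sqrt{v_2}}2\le\frac{\sqrt{v+x}+\sqrt{v-x}}2\le\sqrt v-\frac{x^2}{8\Psi^3}.
\]
The last step uses $\sqrt{1+t}+\sqrt{1-t}\le2-t^2/4$. Apply this to $(q^+,q^-)$ and to $(u^+,u^-)$. One of the two pairs has $x\ge\sigma[X]/2\ge\Psi^2/(8C)$. With Jensen's inequality for the average over $z$, we get $\E\Psi[Y]\le\Psi-\Psi/(512C^2)$.

Part (c) uses the constructions of~\cite{ADGG26}. For the sum, $\Sample$ adds two samples, and $\Coin(y)$ runs the old coin at $y-x$ for a fresh sample $x$. The number $M$ is unchanged, so the slack is $\Delta[X]+\sigma[X]$. We take $\zeta=1$.

For the fiber, $\Sample$ draws samples $x$ until the old coin accepts $z-x$. The output has law proportional to $p_X(x)p_X(z-x)$, as required. A trial succeeds with probability $\zeta=p_{X+X'}(z)/M$, so the cost is $O(c/\zeta)$ by Wald's identity. The average of $\log(1/\zeta)$ over $z$ is $\Delta[X]+\sigma[X]$. The new coin accepts $x$ if the old coin accepts both $x$ and $z-x$. Averaged over $z$, the pair $(x,z-x)$ has the law of $(X,X')$, so the average slack is $2\Delta[X]$.
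\end{proof}

\subsection{Bucketing with little loss of information}

Fix an integer $L\ge9$ and put $\lambda=L^{-1/4}$. Given access to $Y$, draw a sample $y$, and let $\tau$ be the number of calls to $\Coin(y)$ up to and including the first acceptance. Draw $\theta$ uniformly from $\{0,\dots,L-1\}$ and set
\[
k=\lfloor\log\tau\rfloor,\qquad j=\Bigl\lfloor\frac{k+\theta}L\Bigr\rfloor,\qquad a=2^{\max(jL-\theta,0)},\qquad b=2^{(j+1)L-\theta}.
\]
Given $\theta$, the value $j$ occurs exactly when $a\le\tau<b$, and $b\le2^La$. \emph{Bucketing} replaces $Y$ by the conditional law $\widetilde Y$ of $y$ given $(\theta,j)$. Let $\pi=\Pr[j\mid\theta]$ and $\iota=\ent[j\mid\theta]$.

\begin{lemma}\label{lem:bucket}
We have $\iota\le4\lambda^2(\Psi[Y]+3)$, and the following hold.
\begin{enumerate}
\item[(a)] For every subgroup $H$, $\E\,q_H[\widetilde Y]\le q_H[Y]$ and $\E\,u_H[\widetilde Y]\le u_H[Y]+\iota$.
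\item[(b)] $\E\,\Psi[\widetilde Y]\le(1+\lambda)\Psi[Y]+4\lambda$.
\item[(c)] Access to $Y$ of cost $c$ yields access to $\widetilde Y$ of cost $O(cb/\pi)$, where $\E\log(b/\pi)\le L+\Delta[Y]+\iota$ and $\E\Delta[\widetilde Y]\le2L$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the bound $\max(\log t,0)\le0.54\,t$. Given $y$, the variable $\tau r(y)$ has mean $1$ and is at most $t$ with probability at most $t$. Hence
\begin{equation}\label{eq:geom}
\E\bigl[\,|\log(\tau r(y))|\bigm|y\bigr]\le0.54+\log e\le2.
\end{equation}
Let $H$ attain $\Psi[Y]$, and write $|H|p_Y(y)=p_{\bar Y}(\bar y)\,W$, where a bar denotes reduction modulo $H$. Then $\E\log W=u_H[Y]$ and $\E[1/W]\le1$, so $\E|\log W|\le u_H[Y]+2$. It follows that
\[
\E\bigl|\log(|H|p_Y(y))\bigr|\le q_H[Y]+u_H[Y]+2\le\Psi[Y]^2+2.
\]
Put $k_0=\lfloor\log(M|H|)\rfloor$. Since $\tau/(M|H|)=\tau r(y)/(|H|p_Y(y))$, we get $\E|k-k_0|\le\Psi[Y]^2+5$. Let $j_0=\lfloor(k_0+\theta)/L\rfloor$. For fixed $k$, the average of $|j-j_0|$ over $\theta$ is $|k-k_0|/L$. Fact~\ref{fact:int} now gives
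\[
\iota\le\ent[j-j_0]\le4\sqrt{(\Psi[Y]^2+5)/L}\le4\lambda^2(\Psi[Y]+3).
\]

For any subgroup $H$, conditioning on $(\theta,j)$ does not increase $\ent[Y+U_H]$ on average, and it decreases $\ent[Y]$ by at most $\iota$. This proves (a). By Jensen's inequality, $\E\Psi[\widetilde Y]\le\Psi[Y]+\sqrt\iota$. Since $\sqrt\iota\le2\lambda\sqrt{\Psi[Y]+3}\le\lambda(\Psi[Y]+4)$, (b) follows.

For (c), the new sampler draws $x$ from $Y$, calls $\Coin(x)$ fewer than $b$ times, and returns $x$ if the first acceptance time lies in $[a,b)$. Otherwise it starts again. Each trial succeeds with probability $\pi$.

The new coin calls $\Coin(x)$ exactly $b$ times. It accepts if exactly one of the first $a$ calls accepts and at least one of the others does. With $r=r(x)$, this has probability
\[
ar(1-r)^{a-1}\bigl(1-(1-r)^{b-a}\bigr)=a\,r(x)\Pr[a\le\tau<b\mid y=x],
\]
which is proportional to $p_{\widetilde Y}(x)$. So we have access of cost $O(cb/\pi)$. Moreover $b\le2^L\tau$, $\E\log\tau\le\Delta[Y]$ by Jensen's inequality, and $\E\log(1/\pi)=\iota$.

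Finally $a>2^{-L}\tau$, so by~\eqref{eq:geom}
\[
\E\Delta[\widetilde Y]=\E\log\frac1{a\,r(y)}+\ent[j\mid y,\theta]\le L+2+\ent[k\mid y].
\]
Given $y$, the mean of $|k-\lfloor\log(1/r(y))\rfloor|$ is at most $3$. Hence $\ent[k\mid y]\le4\sqrt3<7$, and the slack is at most $L+9\le2L$ on average.
\end{proof}

\subsection{Putting everything together}

Let $\xi>0$ be a sufficiently small absolute constant, and set
\[
L=\lceil(\xi\eps\gamma)^{-4}\rceil,\qquad\lambda=L^{-1/4},\qquad
T=\Bigl\lceil\frac2\gamma\ln\frac{2\gamma\sqrt{CD}}{\lambda}\Bigr\rceil .
\]

\begin{algorithm}[The walk]\label{alg:walk}
Set $X_0=U_A$. For $t=0,\dots,T-1$, make a move from $X_t$ to obtain $Y_t$, and bucket $Y_t$ to obtain $X_{t+1}$. Return the access to $X_T$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Write $\Psi_t=\Psi[X_t]$, and note that $\Psi_0\le2\sqrt{CD}$. Since $\lambda\le\gamma/2$, Lemmas~\ref{lem:move}(b) and~\ref{lem:bucket}(b) give $\E\Psi_{t+1}\le(1-\gamma/2)\E\Psi_t+4\lambda$. Hence $\E\Psi_t\le(1-\gamma/2)^t\Psi_0+8\lambda/\gamma$, and
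\begin{equation}\label{eq:decay}
\E\Psi_T\le\frac{9\lambda}\gamma\le9\xi\eps,\qquad\sum_{t<T}\E\Psi_t\le\frac{2\Psi_0}\gamma+T .
\end{equation}

\emph{Part (a).} By the two lemmas, $\E q_H$ never increases, and $\E u_H$ increases in total by at most
\[
\sum_{t<T}\E\iota_t\le4\lambda^2\Bigl(\frac{2\Psi_0}\gamma+4T\Bigr)
=O\Bigl(\xi^2\eps^2\gamma\Bigl(\sqrt{CD}+\ln\frac{CD}{\xi\eps}\Bigr)\Bigr)\le\eps D.
\]

\emph{Part (b).} We exclude four events, each of probability at most $\eps/16$. The first two are $\Psi_T>\eta$ and $\Delta[X_T]>32L/\eps$. They are bounded by Markov's inequality, using~\eqref{eq:decay} and Lemma~\ref{lem:bucket}(c).

The access to $X_t$ has cost $c_t$, where $c_0=1$, $c_{t+1}=2^{\kappa_t}c_t$, and
\[
\kappa_t=\log\frac{b_t}{\zeta_t\pi_t}+O(1)\ge0.
\]
By Lemmas~\ref{lem:basic}(a), \ref{lem:move} and~\ref{lem:bucket}, the expectation of $\kappa_t$ given the first $t$ rounds is $O(L+\Delta[X_t]+\Psi_t^2)$. Since $\E\Delta[X_t]\le2L$, Jensen's inequality gives $\E\sqrt{\kappa_t}=O(\sqrt L+\E\Psi_t)$. By~\eqref{eq:decay} and Markov's inequality, outside a third event we have
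\[
\log c_T\le\Bigl(\sum_{t<T}\sqrt{\kappa_t}\Bigr)^2=O\Bigl(\frac{T^2L+\Psi_0^2/\gamma^2}{\eps^2}\Bigr)\le(C/\eps)^{O(1)}D .
\]
Here we used $T^2=O(\gamma^{-2}CD/\eps)$. Let $Q_1$ be the resulting bound on $c_T$.

It remains to bound the time spent drawing the values $z$ and $\tau$. For the analysis only, stop the algorithm as soon as the cost bound of the current variable exceeds $Q_1$, or some $\tau$ is about to exceed $Q_1$. Neither happens when $c_T\le Q_1$. The stopped algorithm makes at most $T(Q_1+3)$ calls, each taking at most $Q_1$ steps in expectation given the past. So, outside a fourth event, it takes $O(TQ_1^2/\eps)$ steps. A suitable $Q$ exceeds all of these bounds.
\end{proof}

\section{Extracting a PFR subgroup}

\subsection{Extracting a candidate subgroup}

Given access to $X$ and an integer $b$, let $\Test_b(y)$ draw a sample $x$, call $\Coin(x+y)$ a total of $b$ times, and accept if any call accepts.

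\begin{lemma}\label{lem:extract}
Suppose that we have access to $X$ with cost at most $Q$ and slack at most $\log Q$. Suppose that $\Psi[X]\le\eta$, with the minimum attained at $V$. Then $X-X'$ is within total variation distance $2\eta$ of $U_V$. Moreover, with probability at least $0.9$, we can find in $O(Q^2)$ steps an integer $b=O(Q)$ such that $\Test_b$ decides membership in $V$ with error at most $0.1$ on every input.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}(c), $X$ is within $\eta$ of the uniform law on a coset $x_0+V$. This gives the first claim. Put $r_*=1/(M|V|)$. By~\eqref{eq:qu}, $\log(1/r_*)\le\Delta[X]+u_V[X]$, so $1/r_*\le2Q$.

Closeness in total variation has two further consequences. First, $r(x)\ge r_*/2$ for all but a $2\eta$ fraction of $x\in x_0+V$. Second, $r(X)\in[r_*/2,2r_*]$ with probability at least $1-3\eta$.

Draw a sample $x$, let $\tau$ be the first acceptance time of $\Coin(x)$, and put $b=1000\tau$. With probability at least $0.96$ we have $1/50\le\tau r(x)\le50$. So with probability at least $0.95$,
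\[
10\le br_*\le10^5.
\]
In that case $\tau\le200Q$. By Markov's inequality, a cutoff of $O(Q^2)$ steps loses at most a further $0.01$ in probability.

In $\Test_b$, replace the sample $x$ by a uniform point of $x_0+V$. This changes the acceptance probability by at most $\eta$. If $y\in V$, then $x+y$ is uniform on $x_0+V$, and the test accepts with probability at least $(1-2\eta)(1-e^{-5})$. If $y\notin V$, it accepts with probability at most
\[
b\,\E\,r(x+y)=br_*\Pr[X\in x_0+y+V]\le10^5\eta=0.01.\qedhere
\]
\end{proof}

\subsection{Verifying a good PFR subgroup}

For a subgroup $H$, define
\[
\mu_H=\max_t|A\cap(t+H)|,\qquad\omega(H)=\frac{\mu_H}{\max(|A|,|H|)},\qquad w_H=q_H[U_A]-\log\frac{|A|}{\mu_H}.
\]

\begin{lemma}\label{lem:overlap}
Let $|A+A|\le K|A|$, and let $H$ and $V$ be subgroups.
\begin{enumerate}
\item[(a)] $\cov(H)\le K|A|/\mu_H\le K/\omega(H)$.
\item[(b)] $0\le w_H\le\log K$, and $\dd[U_A;U_H]-w_H=\log\bigl(\sqrt{|A||H|}/\mu_H\bigr)$.
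\item[(c)] $\log(1/\omega(V))\le\max\bigl(q_H[U_A]+u_H[U_V],\ u_H[U_A]+q_H[U_V]\bigr)-w_H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be a largest intersection of $A$ with a coset of $H$. If $x$ ranges over points of $A$ in distinct cosets, the sets $x+B$ are disjoint subsets of $A+A$. This proves (a). The entropy $q_H[U_A]$ lies between $\log(|A|/\mu_H)$ and $\log\cov(H)$, which bounds $w_H$. By~\eqref{eq:qu},
\[
\log(|A|/\mu_H)=q_H[U_A]-w_H,\qquad\log(|H|/\mu_H)=u_H[U_A]-w_H.
\]
Averaging these two identities completes (b). For (c), split $B$ into cosets of $H\cap V$ to get $\log\mu_V\ge\log\mu_H-u_H[U_V]$. Combine this with the two identities and $\log|V|=\log|H|+q_H[U_V]-u_H[U_V]$.
\end{proof}

Now let $G$ be as in Theorem~\ref{thm:main}. For a subgroup given by generators, one can compute its order, test membership and sample uniformly in polynomial time, using the Smith normal form~\cite{KB79}.

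\begin{lemma}\label{lem:select}
Suppose that we are given generators for $s$ subgroups, whose largest value of $\omega$ is $\omega^*$, and a number $R\ge1/\omega^*$. In time polynomial in the input length, $R$ and $\log(1/\delta)$, we can find with probability $1-\delta$ a subgroup $V'$ with $|V'|\le|A|$ and $\cov(V')\le5mK/\omega^*$.
\end{lemma}
\begin{proof}
Draw $O(R\log(2/\delta))$ points $x$ from $A$. With probability $1-\delta/2$, one of them lies in the heaviest coset of the best subgroup. For each $x$ and each listed $V$, estimate
\[
\alpha=\frac{|A\cap(x+V)|}{|A|},\qquad\beta=\frac{|A\cap(x+V)|}{|V|}
\]
by sampling from $A$ and from $x+V$ respectively. By Chernoff's bound, polynomially many samples make all estimates $\hat\alpha,\hat\beta$ accurate to $1/(10R)$, with probability $1-\delta/2$. Choose the pair $(x,V)$ that maximizes $\min(\hat\alpha,\hat\beta)$. It has $\min(\alpha,\beta)\ge0.8\,\omega^*$. So $\hat N=|V|\hat\beta/\hat\alpha$ is within a factor $2$ of $|A|$.

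Adding the generators of $V$ one at a time gives a chain of subgroups from $\{0\}$ to $V$ with indices at most $m$. Let $V'$ be its last member of size at most $\max(1,\hat N/2)$. Then $|V'|\le|A|$, and either $V'=V$ or $|V'|\ge|A|/(4m)$. By Lemma~\ref{lem:overlap}(a) and $|V|/|A|=\alpha/\beta$,
\[
\cov(V')\le\cov(V)\,[V:V']\le\frac K\alpha\max\Bigl(1,\frac{4m\alpha}\beta\Bigr)\le\frac{5mK}{\omega^*}.\qedhere
\]
\end{proof}

\section{Proof of main theorem}

By Theorem~\ref{thm:entropic}, the hypothesis~\eqref{eq:C} holds with an explicit $C=O(\log^2m)$. Let $Q$ be as in Theorem~\ref{thm:walk}.

\begin{algorithm}[Algorithmic PFR]\label{alg:main}
Run $O(\eps^{-1}\log(2/\delta))$ independent trials of the following steps, abandoning any trial that exceeds a budget of $\poly(Q,n,\log m)$ steps.
\begin{enumerate}
\item Run Algorithm~\ref{alg:walk} to obtain $X_T$, and choose $b$ as in Lemma~\ref{lem:extract}.
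\item Draw $s=O(\log|G|)$ samples of $X_T-X_T'$. Keep those accepted by a majority of $O(\log s)$ runs of $\Test_b$.
\item Add the subgroup generated by the kept samples to a list.
\end{enumerate}
Apply Lemma~\ref{lem:select} to the list, with $R=(2K)^{O(C)}$ and failure probability $\delta/2$, and return the result.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The running time is as stated. For correctness, fix a subgroup $H$ that minimizes
\[
F(H)=3(1+\eps)\,\dd[U_A;U_H]-w_H .
\]
Put $q=q_H[U_A]$, $u=u_H[U_A]+\eps D$ and $\rho=(q+u)/2=\dd[U_A;U_H]+\eps D/2$.

Consider one trial, first without its budget. By Theorem~\ref{thm:walk}(a) and Markov's inequality, the bounds
\begin{equation}\label{eq:good}
q_H[X_T]\le(1+\eps)(q+\rho),\qquad u_H[X_T]\le(1+\eps)(u+\rho)
\end{equation}
both hold except with probability at most
\[
\frac1{1+\eps}\Bigl(\frac q{q+\rho}+\frac u{u+\rho}\Bigr)\le\frac1{1+\eps}.
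\]
The last inequality holds because $x\mapsto x/(x+\rho)$ is concave and $(q+u)/2=\rho$. So~\eqref{eq:good} and the event in Theorem~\ref{thm:walk}(b) hold together with probability at least $\eps/(1+\eps)-\eps/4\ge5\eps/12$.

Condition on such an outcome, and let $V$ attain $\Psi[X_T]$. With probability at least $0.9$, Lemma~\ref{lem:extract} gives a valid $b$. Then all the majority votes are correct with probability at least $0.99$. A sample lies in $V$ but outside any given proper subgroup of $V$ with probability at least $1/2-2\eta$. Since a subgroup can grow at most $\log|G|$ times, the samples that lie in $V$ generate $V$ with probability at least $0.99$. By Markov's inequality, the budget is respected with probability at least $0.99$. So a trial lists such a $V$ with probability at least $\eps/3$, and some trial does so with probability at least $1-\delta/2$.

For this $V$, Lemma~\ref{lem:basic}(b), Lemma~\ref{lem:overlap}(c) and~\eqref{eq:good} give
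\[
\log(1/\omega(V))\le3(1+\eps)\rho+1-w_H\le F(H)+3\eps D+1 .
\]
By~\eqref{eq:C} and the minimality of $H$, we have $F(H)\le5C\log K$. So the value of $R$ is large enough, and Lemma~\ref{lem:select} returns $V'$ with $|V'|\le|A|$ and
\[
\cov(V')=O\bigl(m\,K^{1+3\eps}\,2^{F(H)}\bigr).
\]
It remains to bound $F(H)$ by testing particular subgroups $H'$.

\emph{(i)} The bound $F(H)\le5C\log K$ gives $\cov(V')\le(2K)^{O(\log^2m)}$.

\emph{(ii)} Let $H'$ attain $\cov^*$. Then $q_{H'}[U_A]\le\log\cov^*$. Since $|H'|\le|A|$, equation~\eqref{eq:qu} gives $u_{H'}[U_A]\le q_{H'}[U_A]$. Hence $F(H')\le3(1+\eps)\log\cov^*$.

\emph{(iii)} Let $m=2$ and take $H'$ from Theorem~\ref{thm:liao}. By Lemma~\ref{lem:overlap}(b),
\[
F(H')=3(1+\eps)\bigl(\dd[U_A;U_{H'}]-w_{H'}\bigr)+(2+3\eps)w_{H'}\le(14+15\eps)\log K.
\]
So $\cov(V')=O(K^{15+18\eps})$.

Running the algorithm with $\eps/18$ in place of $\eps$ completes the proof.
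\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Run Algorithm~\ref{alg:walk} once with $\eps=1/10$, choose $b$ as in Lemma~\ref{lem:extract}, and return $\Test_b$ and the sampler for $X_T-X_T'$. Impose a budget of $O(Q^2)$ steps.

Fix $H$ with $\dd[U_A;U_H]\le C\log K$. By Theorem~\ref{thm:walk}(a) and Markov's inequality, $q_H[X_T]+u_H[X_T]=O(CD)$ with probability at least $0.9$. With probability at least $2/3$, this holds together with the conclusions of Theorem~\ref{thm:walk}(b) and Lemma~\ref{lem:extract}. Lemmas~\ref{lem:basic}(b) and~\ref{lem:overlap}(c) then give $\omega(V)\ge(2K)^{-O(C)}$. Finally, $\cov(V)\le K/\omega(V)$ and $|V|\le|A|/\omega(V)$.
\end{proof}

\section{Approximate homomorphisms}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
The graph $A=\{(x,f(x))\}$ satisfies $|A+A|\le K|A|$, and one query to $f$ implements either oracle for $A$. Theorem~\ref{thm:main} gives a subspace $V$ with $|V|\le p^n$ and $N:=\cov(V)\le(2K)^{O(\log^2p)}$.

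Let $P$ be the projection of $V$ to $\F_p^n$, and let $V_0=\{y:(0,y)\in V\}$. Since $N$ cosets of $P$ cover $\F_p^n$, we have $|V_0|=|V|/|P|\le N$. By Gaussian elimination, find a linear map $g$ with $(x,g(x))\in V$ for all $x\in P$. If $(x,f(x))$ and $(x',f(x'))$ lie in the same coset of $V$, then $(f-g)(x)-(f-g)(x')\in V_0$. So $f-g$ takes at most $N^2$ values.
\end{proof}

\begin{thebibliography}{BGNRS22}

\bibitem[ACDG26]{ACDG26}
S.~Arunachalam, D.~Castro-Silva, A.~Dutt and T.~Gur.
Classical and quantum polynomial Freiman--Ruzsa algorithms. In \emph{ITCS}, 2026.

\bibitem[ADGG26]{ADGG26}
S.~Arunachalam, A.~Dutt, S.~Grewal and A.~Gupte.
Marton's conjecture in polynomial time. arXiv:2609.20771, 2026.

\bibitem[Ar{\i}09]{Ari09}
E.~Ar{\i}kan.
Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Trans. Inform. Theory}, 55(7):3051--3073, 2009.

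\bibitem[ASSV24]{ASSV24}
E.~Abbe, C.~Sandon, V.~Shashkov and M.~Viazovska.
Polynomial Freiman--Ruzsa, Reed--Muller codes and Shannon capacity. arXiv:2411.13493, 2024.

\bibitem[AT12]{AT12}
E.~Abbe and E.~Telatar.
Polar codes for the $m$-user multiple access channel. \emph{IEEE Trans. Inform. Theory}, 58(8), 2012.

\bibitem[BGNRS22]{BGNRS22}
J.~B{\l}asiok, V.~Guruswami, P.~Nakkiran, A.~Rudra and M.~Sudan.
General strong polarization. \emph{J. ACM}, 69(2), 2022.

\bibitem[CBADG26]{CBADG26}
D.~Castro-Silva, J.~Bri\"et, S.~Arunachalam, A.~Dutt and T.~Gur.
An algorithmic polynomial Freiman--Ruzsa theorem. arXiv:2604.04547, 2026.

\bibitem[CGGW26]{CGGW26}
D.~Castro-Silva, A.~Golovnev, T.~Gur and J.~Wolf.
A quadratic Bogolyubov theorem and quantum worst-case to average-case reductions. arXiv:2612.09000, 2026.

\bibitem[CT06]{CT06}
T.~M.~Cover and J.~A.~Thomas.
\emph{Elements of Information Theory}, 2nd edition. Wiley, 2006.

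\bibitem[GGMT25]{GGMT25}
W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao.
On a conjecture of Marton. \emph{Ann. of Math.}, 201(2):515--549, 2025.

\bibitem[GGMT26]{GGMT26}
W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao.
Marton's conjecture in abelian groups with bounded torsion. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 35(1):1--33, 2026.

\bibitem[KB79]{KB79}
R.~Kannan and A.~Bachem.
Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. \emph{SIAM J. Comput.}, 8(4):499--507, 1979.

\bibitem[Lia24]{Liao24}
J.-J.~Liao.
Improved exponent for Marton's conjecture in $\F_2^n$. arXiv:2404.09639, 2024.

\bibitem[PRS26]{PRS26}
J.~Polcyn, C.~Reiher and T.~Schoen.
The last Schoen theorem. arXiv:2612.02101, 2026.

\bibitem[Rag25]{Rag25}
R.~Raghavan.
Improved bounds for the Freiman--Ruzsa theorem. arXiv preprint, 2025.

\end{thebibliography}

\end{document}
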